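\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\begin{center}
{\bf\Large Coexistence of Infinite Clusters\\[1ex] in Two-Dimensional Markov Random Fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We show that an infinite $0$cluster and an infinite $1$cluster can coexist in a translation-invariant Markov random field on the square lattice.
There is a non-empty open set of finite-range potentials on $\{0,1\}^{\Z^2}$ for which, at all low temperatures, every translation-invariant Gibbs measure has both infinite clusters almost surely.
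Both clusters survive independent thinning, and there are such potentials which are invariant under all lattice symmetries and the spin flip.
Hence the Markov property cannot replace positive association in the planar non-coexistence theorems.
Our second result is that no algorithm can decide whether a given finite-range potential produces coexistence.
\end{abstract}

\section{Introduction}

Let every node of $\Z^2$ carry a random spin $0$ or $1$.
A $0$cluster is a maximal set of nodes with spin $0$ that is connected by nearest-neighbour steps, and $1$clusters are defined likewise.
For $1*$clusters, diagonal steps are allowed as well.
In the plane, clusters of opposite spins obstruct each other, and one would like to know which properties of a measure prevent both from being infinite.

Gandolfi, Keane and Russo \cite{GKR} excluded coexistence for positively associated measures with suitable ergodicity and reflection symmetry.
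Sheffield \cite{Sh} removed the symmetry, assuming instead that the infinite clusters are unique.
By the theorem of Burton and Keane \cite{BK}, uniqueness follows from translation invariance and finite energy.
Carstens \cite{C} treated infinite $0$clusters together with infinite $1*$clusters and weakened the invariance assumptions further.
For general planar graphs see \cite{GHZ}.

All these theorems rest on positive association, which many models of statistical mechanics lack.
Carstens suggested that ergodicity might suffice in combination with \emph{bounded energy}.
This condition says that the conditional probability of any pattern on $n$ nodes is at least some $c_n>0$, and its main examples are Gibbs measures.
For arbitrary measures the suggestion is too optimistic: H\"aggstr\"om and Mester \cite{HM} found a translation-invariant process with bounded energy and coexistence.
In the other direction, Klausen and Kravitz \cite{KK} proved, for bond percolation and without positive association, that coexistence is impossible within a half-plane.

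The process in \cite{HM} is drawn globally and is not constructed from an interaction.
To our knowledge it has remained open whether coexistence can be produced by local interactions at positive temperature, that is, in the following class.

\begin{defi}
A potential is a real function $U$ on $\{0,1\}^Q$, where $Q=\{-q,\dots,q\}^2$.
A probability measure on $\{0,1\}^{\Z^2}$ is a Gibbs measure for $\beta U$ if, for every finite set $A$, the conditional law of $\sigma$ on $A$ given $\sigma$ off $A$ is proportional to
$$
\exp\Big(-\beta\sum_{x:\,(x+Q)\cap A\neq\emptyset}U(\sigma_{x+Q})\Big).
$$
\end{defi}

Such a measure is a Markov random field of finite range and has bounded energy.
The rotations and reflections of $\Z^2$ that fix the origin, together with the spin flip $0\leftrightarrow1$, generate a group of order $16$.
Throughout, $G$ is an arbitrary subgroup of it, for instance the trivial one.

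\begin{thm}\label{main}
There exist $q$, $\beta_0$ and a non-empty open set $\mathcal U$ in the space of $G$-invariant potentials on $\{0,1\}^Q$ such that, for all $U\in\mathcal U$, all $\beta\ge\beta_0$ and every translation-invariant Gibbs measure for $\beta U$, the following holds:
\begin{itemize}
\item[i)] almost surely there are exactly one infinite $0$cluster and exactly one infinite $1$cluster;
\item[ii)] almost surely both still contain an infinite connected set after each node has been deleted independently with probability $(1+e^{9\beta})^{-1}$.
\end{itemize}
\end{thm}

Every potential has an ergodic Gibbs measure \cite{Geo}.
If the potential is $G$-invariant, averaging over $G$ gives another Gibbs measure.
So we obtain:

\begin{cor}
There is an ergodic Markov random field with bounded energy in which an infinite $0$cluster and an infinite $1$cluster almost surely coexist.
There is also such a field which, instead of being ergodic, is invariant under all automorphisms of $\Z^2$ and under the spin flip.
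\end{cor}

The second result shows that, even for Markov fields, the question of when coexistence is excluded has no effective answer.

\begin{thm}\label{undec}
No algorithm can distinguish the following two cases, given $q$ and an integer-valued potential $U$ for which one of them holds:
\begin{itemize}
\item[a)] under every translation-invariant Gibbs measure for $U$, an infinite $0$cluster and an infinite $1$cluster almost surely coexist;
\item[b)] under every such measure, almost surely there is no infinite $0$cluster.
\end{itemize}
\end{thm}

Our potentials have many-body terms and a very large range.
We make no claim about pair interactions or about mixing Markov fields.

Let us describe the proof and its sources.
As in \cite{HM}, the infinite paths become thicker and thicker on their way out.
Here they run through a system of nested combs, which is enforced by a hierarchy of tile sets.
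The fixed-point construction of such hierarchies, with growing zoom factors and with tiles that know their surroundings, is due to Durand, Romashchenko and Shen \cite{DRS}.
It goes back to the reliable automaton of G\'acs \cite{Ga}, as does the sorting of errors into islands.

Thermal errors, however, are not independent of the tiling.
They give different free energies to different tiles, and these differences can grow with the scale much faster than the cost of a defect.
Mi\k{e}kisz \cite{M} identified the corresponding obstacle for ground states; Mi\k{e}kisz and Taati \cite{MT} obtained non-periodic Gibbs measures in four dimensions by using cellular automata.
We remove the obstacle by making every local statistic constant after three changes of scale (Section~3), with a device akin to dual-rail logic.
An exact renormalisation then shows that defects become rarer from scale to scale (Section~4).
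The theorems are deduced in Sections~5 and~6.

\section{Some basic notations and definitions}

Distances are taken in the maximum norm, and $\|\cdot\|$ is the supremum norm of a function.
The $\delta$-components of a set are obtained by linking its nodes whenever their distance is at most $\delta$.
An $L$-square is a translate of $\{0,\dots,L-1\}^2$, and $|X|_L$ is the least number of $L$-squares needed to cover $X$.
Intervals are intervals of integers, and $\Z_4=\Z/4\Z$.

We use the constants
$$
r=2^{14},\qquad R=2^{10}r^2,\qquad \Delta=16R,\qquad \Lambda=7rR
$$
and the scales
$$
N_k=2^{n_0+k},\qquad L_0=N_0-1,\qquad L_{k+1}=N_kL_k\qquad(k\ge0).
$$
Here $n_0$ is a large even integer.
We will require finitely many explicit inequalities, each of which holds for all $k$ once $n_0$ is large enough.

We need the following case of the theorem of Koteck\'y and Preiss \cite{KP}.
Consider a finite set of polymers $\gamma$ with activities $a(\gamma)\ge0$ and a reflexive, symmetric incompatibility relation.
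Let $\Xi$ be the sum of $\prod a(\gamma)$ over all sets of pairwise compatible polymers.

\begin{lem}[\cite{KP}]\label{KP}
Let $d\ge0$.
Suppose that for every $\gamma$ the activities of the polymers incompatible with $\gamma$ sum to at most $e^{-1-d}$.
Then $\log\Xi=\sum_C\varphi(C)$, where $C$ runs through the non-empty sets of polymers that are connected under incompatibility.
The number $\varphi(C)$ depends only on the activities and incompatibilities within $C$, and $|\varphi(C)|\le e^{-d|C|}$.
\end{lem}

\section{A balanced hierarchy of tile sets}

In this section we construct finite sets $S_k$ of labels such that each label of $S_{k+1}$ corresponds to an $N_k\times N_k$ array of labels of $S_k$.
The array is a drawing of a system of equations that describes $S_{k+1}$.
Every wire in the drawing is accompanied by three others, which carry the three remaining values.

\begin{defi}
A layout of period $N$ consists of the following $N\Z^2$-periodic data on a copy of $\Z^2$, whose points we call cells:
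\begin{itemize}
\item two sets $\cH$ and $\cV$, whose connected components are the horizontal and the vertical wires;
\item a tag $f:\Z_4\to\Z_4$ at some of the crossings, that is, of the cells of $\cH\cap\cV$;
\item a paint in $\{0,1,\star,\mathrm{pad}\}$ at each cell.
\end{itemize}
Each cell carries two signals $u,v\in\Z_4$, subject to the following rules.
The signal $u$ vanishes off $\cH$ and agrees on adjacent cells of $\cH$.
The same holds for $v$ and $\cV$.
At a cell with tag $f$ we have $v=f(u)$.
\end{defi}

The \emph{address} of a cell is its class modulo $N$.
Its \emph{colour} is its paint, except that a pad cell has the colour $u \bmod 2$.
Its \emph{type} is the triple $(\tau^H,\tau^V,\text{paint})$.
Here $\tau^H$ records which of the cell and its four neighbours lie in $\cH$, the tag if there is one, and whether the paint is pad.
Likewise $\tau^V$ records membership in $\cV$ and the tag.
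The number of possible types does not depend on $N$.

Given a layout of period $N_k$ for level $k$, a \emph{label} $s\in S_k$ is an address $a$ together with signals on $a+[-R,R]^2$ that obey all rules within this square.
Its colour is that of the cell $a$, and labels of colour $\star$ are called \emph{neutral}.
A label $t$ \emph{matches} $s$ in direction $e\in\{e_1,e_2\}$ if its address is $a+e$ and the signals agree on common cells.
A rectangular array of labels is \emph{valid} if all neighbours match.
Thus a valid array amounts to signals obeying the rules on the $R$-neighbourhood of a rectangle of cells.
Since $|S_k|\le N_k^2\,16^{(2R+1)^2}$ and $\log L_k\le(n_0+k+1)^2$, we have
\begin{equation}\label{entropy}
1+16L_k^2|S_k|\le e^{N_k}.
\end{equation}

\medskip\noindent{\bf The equations.}
Suppose for the moment that the layout of level $k+1$ is known.
Take a Boolean circuit whose input is an address $a$ of level $k+1$ and signals on $a+[-R,R]^2$.
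It has four kinds of parts:
\begin{itemize}
\item[(a)] From $a$ alone it computes $a+e_1$, $a+e_2$ and the types of all cells of $a+[-R,R]^2$.
\item[(b)] For each of these cells it computes from $(\tau^H,u)$ alone the values $u\1_{\{\text{cell}\notin\cH\}}$, $u\1_{\rm pad}$ and $f(u)\1_{\rm tagged}$. For each neighbour it also computes $u\1_{\{\text{cell and neighbour in }\cH\}}$.
\item[(c)] From $(\tau^V,v)$ alone it computes the analogous values for $\cV$, and $v\1_{\rm tagged}$.
\item[(d)] From the paint and $u\1_{\rm pad}$ at the cell $a$ alone it computes two control bits $\kappa_0,\kappa_1$, namely
\begin{equation}\label{control}
(\kappa_0,\kappa_1)=
\begin{cases}
(i,i)&\text{if the colour of the cell $a$ is } i\in\{0,1\},\\
(0,1)&\text{if it is $\star$ and $k$ is even},\\
(1,0)&\text{if it is $\star$ and $k$ is odd}.
\end{cases}
\end{equation}
\end{itemize}
Each rule now says that two outputs agree or that an output vanishes.

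We turn this into equations of the form $y=f(x)$ with unknowns in $\Z_4$.
Every bit of the circuit is an unknown, and we may assume that every input bit enters a gate.
Each binary gate gets a further unknown $x$, and three equations express its inputs as the two binary digits of $x$ and its output as a function of $x$.
The rules give equations in which $f$ is the identity or zero.

Matching in direction $e$ is a list of equalities between a bit of the circuit of $s$ and a bit of the circuit of $t$.
We call each such equality a \emph{port}.
For each port we add a new copy of the first bit, called \emph{outgoing}, and a new copy of the second, called \emph{incoming}.
By inserting copies we may assume that no two equations involve the same pair of unknowns.
Finally, for each equation $y=f(x)$ obtained so far, we put $y^0=y$ and add three new unknowns $y^j=f(x+j)$, $j=1,2,3$.

The solutions of this system are in bijection with $S_{k+1}$.
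As a function of the label, every unknown depends on only one of the following:
\begin{equation}\label{kinds}
\begin{array}{ll}
\text{(a) the address } a, &\text{(b) $(\tau^H,u)$ at one fixed cell } a+d,\\[.5ex]
\text{(c) $(\tau^V,v)$ at one fixed cell } a+d,\quad &\text{(d) $(\text{paint},u\1_{\rm pad})$ at the cell } a.
\end{array}
\end{equation}

\medskip\noindent{\bf The layout of level $k$.}
Write $N=N_k$.
A \emph{track} is a multiple of $\Delta$ in $[8\Delta,N-8\Delta]$ at distance at least $2\Delta$ from $N/2$.
Each unknown and each port receives four tracks of its own, of the form $t_j=t_0+j\Delta$, $0\le j\le3$.
The unknown $\kappa_0$ receives the lowest four and $\kappa_1$ the highest four.
Incoming unknowns lie below $N/2$ and outgoing ones above.
The following objects are repeated periodically.
\begin{itemize}
\item An unknown $x$ has four rows $[\Delta,N-\Delta]\times\{t_j\}$ in $\cH$ and four columns $\{t_j\}\times[\Delta,N-\Delta]$ in $\cV$.
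The crossing of row $j$ with column $j$ is tagged with the identity, and its crossing with column $j+1\bmod 4$ is tagged with $u\mapsto u+1$.
The rules then say that row $j$ and column $j$ carry $x+j$, for some value of $x$.
\item For an equation $y=f(x)$, the crossing of row $j$ of $x$ with column $0$ of $y^j$ is tagged with $f$, for $0\le j\le3$.
\item A port in direction $e_1$ has four wires $[N/2+\Delta,3N/2-\Delta]\times\{t_j\}$.
Wire $j$ is tagged with the identity where it crosses column $j$ of its outgoing unknown, and where it crosses column $j$ of its incoming unknown in the next period.
Ports in direction $e_2$ are drawn in the same way with the coordinates exchanged.
\item There are two horizontal bands $H_i=\Z\times[t_0,t_0+R)$, where $t_0$ is the first track of $\kappa_i$.
There are two vertical bands $V_0=[2\Delta,2\Delta+R)\times\Z$ and $V_1=[N-3\Delta,N-3\Delta+R)\times\Z$.
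\item The paint pad is given to $H_1\cap V_0$, to $H_0\cap V_1$, and to the six squares $[4\Delta,4\Delta+R)\times[t_j,t_j+R)$, where $t_j$, $j=1,2,3$, is a track of $\kappa_0$ or $\kappa_1$.
These eight pads are added to $\cH$, so that each row of $\kappa_0$ and of $\kappa_1$ has one pad.
The other cells of $H_i\cup V_i$ are painted $i$, and all remaining cells are painted $\star$.
\end{itemize}
The four rows or the four columns of an unknown, and the four wires of a port, are called a \emph{bundle}.
An address is \emph{central} if both coordinates lie in $[12\Delta,N-12\Delta)$.
No wire comes within distance $R$ of the cell $0$, so $S_k\neq\emptyset$.

\medskip\noindent{\bf Removing the circularity.}
The layout of level $k$ contains circuits that compute types of level $k+1$.
We resolve this as in \cite{DRS}.
For a program $P$ and an integer $n$, let ${\rm Lay}(P,n)$ be the above layout with $N=2^n$, in which each type circuit is replaced by a tableau circuit.
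This is the standard circuit that simulates $2^{\lfloor n/4\rfloor}$ steps of a fixed universal Turing machine running $P$ on the input $(n+1,\text{address})$.
In \eqref{control} we use the parity of $n$.
There are $O(2^{n/2})$ unknowns, so there are enough tracks for large $n$.

Number the unknowns by their role and, within a tableau, by time and tape position.
Whether two given unknowns are linked by an equation, and by which one, is then found by arithmetic on their numbers and by looking up a bit of $P$.
Hence the type of an address in ${\rm Lay}(P,n)$ is computable in time polynomial in $n$ and the length of $P$.
By Kleene's recursion theorem there is a program $P$ which, on input $(n,a)$, returns the type of $a$ in ${\rm Lay}(P,n)$ in time polynomial in $n$.
For $n\ge n_0$ the simulated runs finish in time, so the tableaux compute the true types.
The layout of level $k$ is ${\rm Lay}(P,n_0+k)$.

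For $s\in S_{k+1}$, let $\Phi(s)$ be the array over $[0,N_k)^2$ in which the unknowns take the values belonging to $s$.

\begin{lem}[Substitution lemma]\label{subst}\mbox{}
\begin{itemize}
\item[i)] The valid $N_k\times N_k$ arrays with lower left address $0$ are exactly the arrays $\Phi(s)$, $s\in S_{k+1}$.
Two of them form a valid array side by side if and only if the corresponding labels match.
\item[ii)] If $s\ne t$, then $\Phi(s)$ and $\Phi(t)$ differ at every position of some $R\times R$ subarray.
\item[iii)] If $s$ has colour $i\in\{0,1\}$, then all entries of $\Phi(s)$ in $H_i\cup V_i$ have colour $i$.
If $s$ is neutral, then for both $i$ all entries in $H_i$ have colour $i$ when $k$ is even, and all entries in $V_i$ have colour $i$ when $k$ is odd.
\end{itemize}
\end{lem}

\pf
On $[-R,N_k+R)^2$ the rules say precisely that the unknowns solve the system and that each port wire copies its outgoing or incoming unknown.
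The overlap of two neighbouring such squares contains only port wires.
This gives i).
If $s\neq t$, then some signal in $[0,N_k)^2$ differs, and every entry within distance $R$ records it.
This gives ii).
Finally, the pad $H_1\cap V_0$ has colour $\kappa_1$ and the pad $H_0\cap V_1$ has colour $\kappa_0$, so iii) follows from \eqref{control}.
\eop

\begin{lem}[Filling lemma]\label{fill}
Suppose that labels are given on the rim of a rectangle with sides at most $R$, and that neighbours along the rim match.
Then they extend to a unique valid array on the rectangle.
\end{lem}

\pf
Let $y$ be a cell within distance $R$ of the rectangle.
The square $y+[-R,R]^2$ meets the rectangle in a subrectangle that contains a corner.
So the rim positions which record the signals at $y$ form a non-empty connected set, and they all record the same values.
Any two adjacent such cells $y,y'$ are both recorded at some corner.
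Hence these signals obey the rules.
\eop

A \emph{block} is a valid $5\times5$ array.
Applying $\Phi$ to each entry of a block $b$ of level $k+1$ gives a valid array of level $k$.
For a function $h$ on blocks of level $k$, let $T_kh(b)$ be the sum of $h$ over the $N_k^2$ blocks of this array that are centred in the image of the middle entry of $b$.
Clearly $\|T_kh\|\le N_k^2\|h\|$.

\begin{lem}[Balance lemma]\label{balance}
For every $k$ and every $h$, the function $T_{k+2}T_{k+1}T_kh$ is constant.
\end{lem}

\pf
We first note that, at any level, the following multisets in $\Phi(s)$ do not depend on $s$:
\begin{itemize}
\item[(B1)] the triples $(\text{tag},u,v)$ over all crossings in $[0,N)^2$, tagged or not;
\item[(B2)] for each $d\in[-R,R]^2$, the pairs $(\tau^H,u)$ over the cells of $d+[0,N)^2$, and likewise the pairs $(\tau^V,v)$ and $(\text{paint},u\1_{\rm pad})$.
\end{itemize}
Indeed, each bundle carries every element of $\Z_4$ once.
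A horizontal and a vertical bundle cross completely or not at all.
Moreover, if tags are ignored, the four wires of a bundle have equally many cells of each $\tau^H$, respectively $\tau^V$, in $d+[0,N)^2$.
So the claims hold when tags are ignored.
The tagged cells come in groups of four with a common tag $f$, in which $(u,v)$ runs through the graph of $f$.
Their contribution is therefore independent of $s$, and by subtraction so is that of the untagged cells.

Now we apply the three maps in turn.
A block records the signals in a square of side $2R+5$, which meets at most one horizontal and one vertical wire.
Hence $T_kh$ is a sum of functions of the form $F(x(s),x'(s))$, where $s\in S_{k+1}$ is the middle entry and $x,x'$ are unknowns.

The map $T_{k+1}$ sends such a function to
\begin{equation}\label{second}
t\longmapsto\sum_{a\in[0,N_{k+1})^2}F\big(x(\Phi(t)_a),x'(\Phi(t)_a)\big),\qquad t\in S_{k+2}.
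\end{equation}
We use \eqref{kinds}.
Distinct parallel wires are more than $2R$ apart, and so are pads and vertical wires.
Hence a summand depends on the signal of at most one wire, with one exception.
The exception arises when, say, $x$ is of kind (b) with $a+d\in\cH$ and $x'$ is of kind (c) with $a+d'\in\cV$.
There is exactly one such $a$ for each crossing, and the types $\tau^H,\tau^V$ near all crossings agree up to the tag.
So the exceptional summands are the values of one fixed function at the triples in (B1), and their sum is constant.
Thus \eqref{second} is a constant plus a sum of functions $F(x(t))$ of single unknowns.

Finally, $T_{k+2}$ sends a function of a single unknown to a constant.
This is clear for kind (a), and it is (B2) for the other kinds.
\eop

\section{Defects become rarer from scale to scale}

In this section we work on the torus $(\Z/M\Z)^2$.
A \emph{$k$-tile} is an $L_k$-square together with a label in $S_k$ and an \emph{orientation} in $G$.
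The group $G$ acts on tiles by moving the square and multiplying the orientation.
The notions of Section~3 apply as they stand to tiles of trivial orientation, and are carried over to the other orientations by this action.
Tiles of different orientations never match.
In particular, a $(k+1)$-tile $t$ is divided into an array $\Phi(t)$ of $k$-tiles, its \emph{subtiles}.
Lemma~\ref{balance} remains true for $G$-invariant functions on blocks of tiles, since $T_k$ commutes with $G$.

\begin{defi}
A $k$-patchwork is a set $\xi$ of disjoint $k$-tiles such that any two of them which contain adjacent nodes share a side and match.
The nodes not covered by $\xi$ are called dead and form the set $D(\xi)$.
The $100L_k$-components of $D(\xi)$ are the defects of $\xi$.
\end{defi}

Different parts of a patchwork need not be aligned with each other.
However, the tiles that meet a rectangle without dead nodes form a valid array.
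Also, $|D(\xi)|_{L_k}$ is the sum of $|X|_{L_k}$ over the defects $X$.

\begin{defi}
A $k$-model of strength $J$ is a probability measure on $k$-patchworks together with a representation by weights of the form
$$
W(\xi)=e^{h(\xi)}w(\xi),\qquad h(\xi)=\sum_{\text{\rm blocks }b\subset\xi}h(b),\qquad w(\xi)=\prod_{\text{\rm defects }X}w(X,\xi).
$$
Here $h$ and $w$ are invariant under translations and $G$.
The factor $w(X,\xi)$ depends only on $X$ and the tiles within distance $20L_k$ of $X$, and it satisfies
$$
0\le w(X,\xi)\le e^{-J|X|_{L_k}}.
$$
\end{defi}

The $2RL_k$-components of $D(\xi)$ are called \emph{islands}.
An island $I$ is \emph{small} if $|I|_{L_k}\le r$.
Let $\xi^+$ be the set of $(k+1)$-tiles all of whose subtiles belong to $\xi$.
By Lemma~\ref{subst}, $\xi^+$ is a $(k+1)$-patchwork, and $D(\xi^+)$ lies within distance $L_{k+1}$ of $D(\xi)$.

Our aim is to sum out the small islands.
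What remains is a model of the same form on the next scale, in which a defect requires many defects of the old scale.

\begin{prop}\label{RG}
Let $M\ge1000L_{k+1}$ and $J\ge N_k^4$.
Let $\xi$ follow a $k$-model $(h,w)$ of strength $J$ with $\|h\|\le J/N_k^2$, and let $|c|\le J$.
Then $\xi$ can be coupled with a patchwork $\xi'$ following a $(k+1)$-model $(h',w')$ of strength $16J$ such that
\begin{itemize}
\item[i)] $h'=T_kh+\chi-c$, where $\|\chi\|\le e^{-J/4}$;
\item[ii)] for every $t\in\xi'$, each $R\times R$ subarray of $\Phi(t)$ contains fewer than $R/2$ tiles that are not in $\xi$;
\item[iii)] $w'(\eta^+)\ge \exp\big(-51J|D(\eta^+)|_{L_{k+1}}\big)\,w(\eta)$ for every $k$-patchwork $\eta$ without small islands.
\end{itemize}
\end{prop}

\pf
Write $N=N_k$, $L=L_k$ and $L'=NL$.
Every construction below commutes with translations and with $G$.

\medskip\noindent\emph{Step 1: cleaning.}
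Let $I$ be a small island.
Its diameter is at most $r(2R+1)L$, so we may argue in the plane.
Among the sets that contain $I$ and are unions of rectangles at mutual distances greater than $10L$, there is a smallest one.
To obtain it, divide $I$ into at most $r$ pieces, each inside an $L$-square, and take their bounding boxes.
Then repeatedly replace two boxes at distance at most $10L$ by their common bounding box.
The result has at most $r$ rectangles, whose widths and whose heights each sum to at most $11rL$.

For each of these rectangles, no node at distance exactly $2L$ from it is dead.
The tiles containing these nodes form a rim as in Lemma~\ref{fill}.
We replace everything inside the rim by the unique valid filling.
The rims lie within distance $3L$ of their rectangles, so these replacements do not interfere with each other.
Altogether they insert at most $(17r)^2<R/2$ tiles, all within distance $14rL$ of $I$.

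Doing this for all small islands of $\xi$ gives its \emph{cleaning} $\eta$.
This is a patchwork whose islands are the remaining islands of $\xi$.
Since distinct islands are more than $2RL$ apart, an $R\times R$ array of tiles meets the replacements of at most one of them.
We will choose $\xi'\subset\eta^+$, so ii) holds.

\medskip\noindent\emph{Step 2: expansion.}
Fix a patchwork $\eta$ without small islands.
A polymer is a pair $\gamma=(\zeta,y)$, where $\zeta$ is a patchwork with cleaning $\eta$ and exactly one small island $I$, and $y\in I$ is a node called the root.
Its activity is
$$
a(\gamma)=\frac1{|I|}\,e^{h(\zeta)-h(\eta)}\prod_{\text{defects }X\subset I}w(X,\zeta).
$$
Two polymers are incompatible if their islands are within distance $2RL$.
Compatible polymers change disjoint sets of blocks, and they affect neither each other's defect weights nor those of $\eta$.
Hence the patchworks with cleaning $\eta$ have total weight $W(\eta)\,\Xi(\eta)$.

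At most $50(17r)^2\le15R$ blocks contribute to $h(\zeta)-h(\eta)$, so $a(\gamma)\le e^{-9J/10}$.
The roots of incompatible polymers are within distance $\Lambda L$.
The polymers with root $y$, and their activities, are determined by $\eta$ within distance $\Lambda L$ of $y$.
An $L$-square contains the lower left corner of at most one tile of a patchwork.
By \eqref{entropy}, there are therefore at most $e^{N(2\Lambda+3)^2}\le e^{J/100}$ polymers with a given root, and at most $e^{J/10}$ that are incompatible with a given one.
So Lemma~\ref{KP} applies with $d=J/2$.

A \emph{chain} is a non-empty finite multiset $Y$ of nodes that has a single $\Lambda L$-component; $|Y|$ is counted with multiplicity.
By counting spanning trees, the number of chains with $|Y|=m$ through a given node is at most
\begin{equation}\label{chains}
\big(4(2\Lambda L+1)^2\big)^m\le e^{Jm/100}.
\end{equation}
Grouping the sets $C$ in Lemma~\ref{KP} by their multisets of roots, we get
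$$
\log\Xi(\eta)=\sum_Y\varphi_Y(\eta),\qquad |\varphi_Y(\eta)|\le e^{J|Y|/100-J|Y|/2}\le\varepsilon_Y:=e^{-J|Y|/3}.
$$
Here $\varphi_Y$ depends only on $\eta$ within distance $\Lambda L$ of $Y$.

\medskip\noindent\emph{Step 3: marking.}
Call $Y$ short if $|Y|\le r$, and long otherwise.
For long $Y$ write
$$
e^{\varphi_Y}=e^{-\varepsilon_Y}(1+\psi_Y),\qquad\text{so that}\qquad 0\le\psi_Y\le3\varepsilon_Y.
$$
Given $\eta$, mark each long chain independently with probability $\psi_Y/(1+\psi_Y)$, and let $\cY$ be the finite set of marked chains.
The product of all $e^{-\varepsilon_Y}$ is positive and does not depend on $\eta$.
Hence the law of $(\eta,\cY)$ is proportional to
\begin{equation}\label{joint}
\exp\Big(h(\eta)+\sum_{Y\text{ short}}\varphi_Y(\eta)-\frac{cM^2}{L'^2}\Big)\;w(\eta)\prod_{Y\in\cY}\psi_Y(\eta).
\end{equation}
Let $B$ be the union of $D(\eta)$ and the marked chains, and let $\xi'$ consist of the tiles of $\eta^+$ that avoid $B$.
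Then $D(\xi')$ contains $B$ and lies within distance $L'$ of $B$.

\medskip\noindent\emph{Step 4: the new weights.}
We split the exponent in \eqref{joint} into local terms.
The term $h(b)$ is located at the middle tile of $b$.
A term $\varphi_Y/|Y|$ is located at each point of the short chain $Y$, with multiplicity.
A term $-c/L'^2$ is located at each node.
Since $N\ge r(\Lambda+1)$, every term depends only on $\eta$ within distance $L'$ of its location.

The terms located in the middle tile of a block $b\subset\xi'$ depend only on $b$.
Their sum is $h'(b):=T_kh(b)+\chi(b)-c$, where $\chi$ collects the short chains.
By \eqref{chains}, $\|\chi\|\le e^{-J/4}$, which is i).
Every other term is located within distance $2L'$ of a unique defect $X$ of $\xi'$, and we assign it to $X$.
Put $n=|X|_{L'}$.
The $2L'$-neighbourhood of $X$ is covered by $25n$ squares of side $L'$.
So the terms assigned to $X$ have total absolute value at most
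\begin{equation}\label{boundary}
25n\big(N^2\|h\|+|c|+e^{-J/4}\big)\le51Jn.
\end{equation}

Now fix $\xi'$ and sum \eqref{joint} over all pairs $(\eta,\cY)$ that produce it.
Each tile of $\eta$ which is not a subtile of $\xi'$, each island of $\eta$ and each marked chain lies in a single defect of $\xi'$.
The conditions on $(\eta,\cY)$ are the following:
$\eta$ is a patchwork, it has no small island, and every tile of $\eta^+\setminus\xi'$ meets $B$.
Defects of $\xi'$ are more than $100L'$ apart.
So these conditions, like the remaining factors of \eqref{joint}, split into separate ones for the defects, each involving only tiles of $\xi'$ within distance $20L'$.
The sum is therefore
$$
e^{h'(\xi')}\prod_Xw'(X,\xi'),
$$
where $w'(X,\xi')\ge0$ is a sum over the tiles and marked chains inside $X$.
Keeping only the summand that belongs to $(\eta,\emptyset)$ and using \eqref{boundary} gives iii).

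It remains to bound $w'(X,\xi')$ from above.
Consider an island $I$ of $\eta$ or a marked chain $Y$, and let $m=|I|_L$ or $m=|Y|$, respectively.
In both cases $m>r$.
The set is covered by $m$ squares of side $L$ which are connected by links of length at most $\Lambda L$.
A walk around a spanning tree visits them all, and it can be cut into at most $3m/r$ pieces of at most $r$ squares.
Each piece fits into an $L'$-square, whose $L'$-neighbourhood is covered by nine such squares.
Hence the sum of the numbers $m$ over all islands and marked chains in $X$ is at least $rn/27$.
It follows that the factors $w$ and $\psi_Y$ belonging to $X$ have a product of at most
$$
e^{-Jrn/162}\prod_{Y\in\cY,\;Y\subset X}3e^{-J|Y|/6}.
$$
By \eqref{chains}, the sum of the last product over all sets of chains in $X$ is at most $e^n$.
By \eqref{entropy}, there are at most $e^{N^3n}\le e^{Jn}$ choices for the tiles in $X$.
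Together with \eqref{boundary}, this gives
$$
w'(X,\xi')\le e^{(53-r/162)Jn}\le e^{-16Jn}.
$$
\eop

\section{Coexistence of an infinite $0$cluster and an infinite $1$cluster}

We now define the potential and prove Theorem~\ref{main} in three steps.
First, we say what it means for a spin configuration to show a tile in spite of errors.
Second, we use Proposition~\ref{RG} to prove that the origin lies in a shown tile on all large scales.
Third, we join the bands of these tiles to infinite paths.

To each label $s\in S_0$ we assign a \emph{picture} in $\{0,1\}^{[0,L_0)^2}$.
It has spin $1$ at the centre and on some $2\times2$ squares, and also on the outer ring of nodes if $s$ has colour $1$.
All other spins are $0$.
The centre, the ring and the small squares are at mutual distances at least $4$.
We choose the small squares so that the images of all pictures under all elements of $G$ are distinct; $O(\log N_0)$ of them suffice.
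Every $0$-tile then has a picture, which determines its label and orientation.
In the picture of an array, the centres are the only nodes whose spin differs from that of all four neighbours.

Let $2q+1=3L_0$.
Put $U_0=-1$ on the pictures of valid $3\times3$ arrays of $0$-tiles, and $U_0=0$ on all other patterns.
We take
$$
\mathcal U=\{U_0+\Psi:\ \Psi\text{ is $G$-invariant},\ \|\Psi\|<N_0^{-11}\},\qquad\beta_0=2L_0^2N_0^4.
$$
Fix $U=U_0+\Psi\in\mathcal U$, $\beta\ge\beta_0$ and a translation-invariant Gibbs measure $\mu$ for $\beta U$.
Let $\sigma$ have law $\mu$, and let $\Pi$ be the independent set of deleted nodes.
We write $\mathbb P$ for the law of $\omega=(\sigma,\Pi)$.

A $0$-tile is \emph{present} if it is the middle tile of a valid $3\times3$ array whose picture appears in $\sigma$ at that place.
Suppose that two present tiles overlap or contain adjacent nodes.
Then the centre of the second is one of the nine centres in the array of the first, so the second tile belongs to that array.
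Hence the present tiles form a patchwork.

\begin{defi}
A $0$-tile is shown if it is present and its $3\times3$ array avoids $\Pi$.
A $(k+1)$-tile $t$ is shown if every $R\times R$ subarray of $\Phi(t)$ contains fewer than $R/2$ tiles that are not shown.
\end{defi}

\begin{lem}\label{rigid}
Two shown $k$-tiles whose lower left corners are within distance $L_k/2$ are equal.
\end{lem}

\pf
For $k=0$ this holds because present tiles are disjoint.
Let $t,t'$ be two such $(k+1)$-tiles.
In their overlap there are $R\times R$ subarrays of $\Phi(t)$ and $\Phi(t')$ that are displaced from each other by at most $L_k/2$.
At some position both entries are shown, and by induction they are equal.
Comparing their orientations and addresses, we see that $t$ and $t'$ have the same orientation and occupy the same square.
The same argument now shows that $\Phi(t)$ and $\Phi(t')$ agree somewhere in every $R\times R$ subarray.
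By Lemma~\ref{subst}~ii), $t=t'$.
\eop

Let $E_k$ be the following local event: there is a $(k+1)$-tile $t_{k+1}$ all of whose subtiles are shown, and the origin lies in a subtile of $t_{k+1}$ with central address.

\begin{lem}\label{typical}
For all $k\ge3$ we have $\mathbb P(E_k^c)\le(36+48\Delta)/N_k$.
\end{lem}

\pf
Fix $k$, and let $M$ be a large multiple of $L_k$.
Below, $C$ denotes constants that do not depend on $M$.
Let $\nu_M$ be the law of $\omega$ on the torus with weights
$$
\exp\Big(-\beta\sum_xU(\sigma_{x+Q})-9\beta|\Pi|\Big),
$$
and let $\xi_0$ be the patchwork of shown $0$-tiles.

\medskip\noindent\emph{The initial model.}
We claim that $\xi_0$ follows a $0$-model of strength $J_0=\beta/(2L_0^2)\ge N_0^4$.
Sum the weights of all $\omega$ with $\xi_0=\xi$.
On the tiles of $\xi$, the configuration $\omega$ is prescribed.
Whether a tile is shown depends only on $\omega$ within distance $L_0$ of it.
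So the condition $\xi_0=\xi$ splits into separate conditions for the defects.

Up to a constant, $\sum_xU_0(\sigma_{x+Q})$ is $L_0^{-2}$ times the number of nodes not covered by present tiles.
These nodes, and those of $\Pi$, are dead.
A node of $\Pi$ prevents at most nine present tiles from being shown.
Hence $U_0$ and $\Pi$ contribute a factor of at most $e^{-2J_0|X|}$ for each defect $X$.

The terms $-\beta\Psi(\sigma_{x+Q})$ with $x$ in the middle tile of a block $b$ sum to a function $h_0(b)$, and
$$
\|h_0\|\le2J_0L_0^4\|\Psi\|\le2J_0N_0^{-7}.
$$
Every other such term has $x$ within distance $2L_0$ of a defect, to which we assign it.
Thus
$$
w_0(X,\xi)\le\big(4e^{-2J_0}\big)^{|X|}\exp\big(50J_0L_0^4\|\Psi\|\,|X|_{L_0}\big)\le e^{-J_0|X|_{L_0}},
$$
which proves the claim.

\medskip\noindent\emph{Iteration.}
We apply Proposition~\ref{RG} for $j=0,\dots,k-1$, with $J_j=16^jJ_0\ge N_j^4$.
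Let $\chi_j$ be the function obtained in step $j$, and put $\chi_{-1}=h_0$ and $\chi_{-2}=\chi_{-3}=0$.
In step $j$ we choose $c=T_jT_{j-1}T_{j-2}\chi_{j-3}$, which is a constant by Lemma~\ref{balance}.
By induction,
$$
h_j=\chi_{j-1}+T_{j-1}\chi_{j-2}+T_{j-1}T_{j-2}\chi_{j-3}.
$$
For $j\le2$, the bound on $h_0$ gives $\|h_j\|\le J_j/N_j^2$ and $|c|\le J_j$.
For $j\ge3$, both $\|h_j\|$ and $|c|$ are at most $3N_j^6e^{-J_{j-3}/4}\le1$.
So the hypotheses of the proposition hold in every step.
We obtain a patchwork $\xi_k$ that follows a $k$-model $(h_k,w_k)$ of strength $J=J_k$ with $\|h_k\|\le1$.
By part ii) of the proposition, all its tiles are shown.

\medskip\noindent\emph{Energy against entropy.}
Write $N=N_k$ and $V=M^2/L_k^2$.
Valid arrays of any size exist, since we may apply $\Phi$ repeatedly to a label of high level.
Let $\sigma$ be the picture of a valid square array of $0$-tiles of side $M/L_0-1$, completed by zeros, and let $\Pi=\emptyset$.
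The shown $0$-tiles form a patchwork $\eta$ whose dead set is a cross of at most $CM$ nodes, and $w_0(\eta)\ge e^{-CM}$.
Each of $\eta,\eta^+,\eta^{++},\dots$, up to level $k$, has a single island, which is not small and has at most $CM$ nodes.
By part iii) of the proposition, the total weight of the $k$-model is at least $e^{-V-CM}$.

On the other hand, by \eqref{entropy} there are at most $e^{NV}$ patchworks.
Therefore
$$
\mathrm{Prob}\big(|D(\xi_k)|_{L_k}>4NV/J\big)\le e^{(N+2-4N)V+CM}.
$$
Suppose that $|D(\xi_k)|_{L_k}\le4NV/J$.
Then the fraction of nodes within distance $L_{k+1}$ of $D(\xi_k)$ is at most $36N^3/J\le36/N$.
Every other node lies in a tile of $\xi_k^+$, and the non-central subtiles cover a fraction of at most $48\Delta/N$ of such a tile.
So, outside an event of $\nu_M$-probability at most $e^{-V+CM}$, the translates of $E_k$ fail at no more than $(36+48\Delta)M^2/N$ nodes.

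Finally, identify the torus with an $M$-square in $\Z^2$.
Changing the boundary condition changes the energy by at most $CM$.
Hence the marginal of $\mathbb P$ on this square is at most $e^{CM}\nu_M$, and the exceptional event has $\mathbb P$-probability tending to $0$.
At all but $CM$ nodes, the translate of $E_k$ is the same event on the torus and in the plane.
Taking expectations, using translation invariance and letting $M\to\infty$ proves the lemma.
\eop

For the third step we attach connected sets to shown tiles of trivial orientation.
A \emph{window} of a $(k+1)$-tile is an $R\times R$ array of subtiles whose lower left address is divisible by $R$.
Each band is a union of windows.
A window has colour $i$ if all its tiles do.

\begin{lem}[Core lemma]\label{core}
Let $i\in\{0,1\}$.
Every shown $k$-tile of colour $i$, and every window of colour $i$ in a shown $(k+1)$-tile, contains a non-empty connected set of nodes with spin $i$ outside $\Pi$, called its core.
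The cores can be chosen so that, for two such tiles or two such windows that share a side, the union of the cores is connected.
\end{lem}

\pf
The core of a $0$-tile is its outer ring.
Suppose that cores of $k$-tiles have been defined.
Call a row or column of a window sound if all its tiles are shown.
Let the core of the window be the union of the cores of the tiles in its sound rows and columns.
It is connected, because there is at least one sound row and one sound column.
Two windows that share a side contain together fewer than $R$ tiles that are not shown.
So some sound row or column runs through both, and it joins their cores.

Let the core of a $(k+1)$-tile of colour $i$ be the union of the cores of its windows in $H_i\cup V_i$.
These windows have colour $i$ by Lemma~\ref{subst}~iii).
They form a cross which continues into the cross of any tile of colour $i$ that shares a side with the given one.
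\eop

\noindent{\bf Proof of Theorem \ref{main}: }
By Lemma~\ref{typical} and the Borel--Cantelli lemma, almost surely $E_k$ occurs for all large $k$.
For such $k$, the tile $t_{k+1}$ is shown and contains the origin, so it lies well inside $t_{k+2}$.
Its corner is within distance $L_{k+1}/2$ of the corner of a subtile of $t_{k+2}$.
By Lemma~\ref{rigid} it equals that subtile.
So $t_{k+1}$ is a subtile of $t_{k+2}$ with central address, and in particular it is neutral.
All these tiles have the same orientation.
After applying an element of $G$, we may assume that it is trivial.

Fix $i\in\{0,1\}$.
Let $K_k$ be the union of the cores of the windows of $t_{k+1}$ in the band $H_i$ if $k$ is even, and in the band $V_i$ if $k$ is odd.
By Lemmas~\ref{subst}~iii) and~\ref{core}, this is a connected set of undeleted nodes with spin $i$.
Its diameter tends to infinity with $k$.
We claim that $K_k$ is joined to $K_{k+1}$ by undeleted nodes with spin $i$.

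Let $k$ be even; the other case follows by exchanging rows and columns.
Consider the row of $\Phi(t_{k+2})$ that contains $t_{k+1}$.
All its tiles are shown.
Since its height is central, they are all neutral, apart from those in $V_0$, which have colour $0$, and those in $V_1$, which have colour $1$.
The tile $t_{k+1}$ lies between $V_0$ and $V_1$.
So a run of neutral tiles leads from $t_{k+1}$ to a tile $t^*$ of colour $i$ in $V_i$.
In each tile of the run, and in $t^*$, the band $H_i$ has colour $i$.
The cores of the windows of these bands join $K_k$ to the core of $t^*$.
This core is part of $K_{k+1}$, because $k+1$ is odd and all subtiles of $t_{k+2}$ are shown.

Thus, for both values of $i$, there is almost surely an infinite connected set of undeleted nodes with spin $i$.
A translation-invariant measure with finite energy has almost surely at most one infinite cluster of each spin \cite{BK}.
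This proves i) and ii).
\eop

\section{Coexistence is undecidable}

The control bits \eqref{control} decide which colour passes at the crossing of two bands.
We let this decision depend on a computation.

\medskip\noindent{\bf Proof of Theorem \ref{undec}: }
Let $G$ be trivial, and let $\mathsf M$ be a Turing machine.
We modify \eqref{control} as follows: if $\mathsf M$ halts on the empty input within $n_0+k$ steps, then neutral labels receive $(\kappa_0,\kappa_1)=(1,1)$.
Types can still be computed in polynomial time, with a polynomial bound that is computable from $\mathsf M$.
So a suitable $n_0$, and with it the integer-valued potential $U=\beta_0U_0$, can be computed from $\mathsf M$.
Of the lemmas above, only the statement about neutral labels in Lemma~\ref{subst}~iii) is affected.

If $\mathsf M$ never halts, nothing has changed, and case a) holds.

Suppose that $\mathsf M$ halts.
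Then for all large $k$ the whole of $H_1\cup V_1$ has colour $1$ in every neutral $(k+1)$-tile.
As before, almost surely for all large $k$, the tile $t_{k+1}$ is a subtile of $t_{k+2}$ with central address.
It and its eight neighbours are then shown and neutral.
Their bands $H_1$ and $V_1$ contain a rectangular ring of windows which surrounds the origin at distance at least $RL_k$.
By Lemma~\ref{core}, the cores of consecutive windows are joined within these two windows.
This gives a closed path of spins $1$ that winds around every node within distance $L_k$ of the origin.
Hence all $0$clusters are finite, and case b) holds.

An algorithm that distinguishes a) from b) would therefore solve the halting problem.
\eop

\begin{thebibliography}{99}

\bibitem{BK} R.~M. Burton and M. Keane, Density and uniqueness in percolation, \emph{Comm. Math. Phys.} 121 (1989), 501--505.

\bibitem{C} S. Carstens, Non-coexistence of infinite clusters in two-dimensional dependent site percolation, arXiv:1103.0901.

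\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.

\bibitem{Ga} P. G\'acs, Reliable cellular automata with self-organization, \emph{J. Stat. Phys.} 103 (2001), 45--267.

\bibitem{GKR} A. Gandolfi, M. Keane and L. Russo, On the uniqueness of the infinite occupied cluster in dependent two-dimensional site percolation, \emph{Ann. Probab.} 16 (1988), 1147--1157.

\bibitem{Geo} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.

\bibitem{GHZ} A. Glazman, M. Harel and N. Zelesko, Planar percolation and the loop $O(n)$ model, preprint, 2025.

\bibitem{HM} O. H\"aggstr\"om and P. Mester, Some two-dimensional finite energy percolation processes, \emph{Electron. Commun. Probab.} 14 (2009), 42--54.

\bibitem{KK} F.~R. Klausen and N. Kravitz, Half-plane non-coexistence without FKG, arXiv:2602.12261.

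\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986), 491--498.

\bibitem{M} J. Mi\k{e}kisz, Stable quasicrystalline ground states, \emph{J. Stat. Phys.} 88 (1997), 691--711.

\bibitem{MT} J. Mi\k{e}kisz and S. Taati, Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions, arXiv:2512.24436.

\bibitem{Sh} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
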